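\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[linktocpage]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sJ}{\mathsf J}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}

\title[Regularity of the weak inverse mean curvature flow]{Regularity of weak solutions of the inverse mean curvature flow at almost every time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
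We prove partial regularity for the Huisken--Ilmanen weak inverse mean curvature flow. In every dimension, almost every level set of a weak solution moves classically outside a closed subset of zero area. If the ambient dimension is at most seven and the solution is proper, the entire flow is classical outside a closed set of times whose Minkowski dimension is locally at most $1/3$. No curvature or star-shapedness condition is imposed.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns a degenerate elliptic equation from Riemannian geometry. We begin with the notation. Throughout, $(M,g)$ is a smooth Riemannian manifold of dimension $n=m+1\ge2$, without boundary or compact components. It need not be complete. A family of hypersurfaces with unit normal $\nu$ and mean curvature $H=\dv\nu$ moves by inverse mean curvature flow if
\begin{equation}\label{flow}
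\partial_tx=\frac{\nu}{H},\qquad H>0.
\end{equation}
If the hypersurface at time $t$ is $\{u=t\}$, then \eqref{flow} becomes
\begin{equation}\label{level}
\dv\Bigl(\frac{\nabla u}{|\nabla u|}\Bigr)=|\nabla u|.
\end{equation}
Equation \eqref{flow} is fully nonlinear and parabolic in the cone $\{H>0\}$. Its diffusion coefficient $H^{-2}$ is infinite on the boundary of this cone, and classical solutions can reach that boundary in finite time. Huisken and Ilmanen therefore introduced the following notion.

\begin{definition}\cite{HI1}\label{weak}
A locally Lipschitz function $u$ on $M$ is a \emph{weak solution} of \eqref{level} if
\[
\int_K|\nabla u|+u|\nabla u|\le\int_K|\nabla v|+v|\nabla u|
\]
whenever $v$ is locally Lipschitz and $\{u\ne v\}$ lies in the compact set $K$. It is \emph{proper} on an open interval $I$ if $u^{-1}([a,b])$ is compact for all $[a,b]\subset I$.
\end{definition}

A point is \emph{regular} if $u$ is smooth and $\nabla u\neq0$ in a neighborhood of it. The regular points form an open set $\cR$, in which the level sets solve \eqref{flow} classically. A time $t$ is \emph{regular} if $\{u=t\}\subset\cR$, and \emph{singular} otherwise. For instance, $t$ is singular if $\{u=t\}$ has positive volume, in which case the flow is said to \emph{jump}.

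The basic regularity problem is whether a weak solution is a classical flow at most times. The earlier results known to the author either give at most $C^{1,1}$ regularity of the level sets, or give smoothness in special situations, such as short times or star-shaped level sets. They are reviewed in Section~\ref{known}. We answer the question affirmatively for proper solutions when $n\le7$, and prove almost everywhere regularity in general.

\subsection{Regularity of General Weak Solutions}
We start with a local statement that holds in all dimensions.

\begin{theorem}\label{main1}
Let $u$ be a weak solution of \eqref{level}. Then $\nabla u=0$ almost everywhere in $M\setminus\cR$. Equivalently,
\[
\mathcal H^{n-1}(\{u=t\}\setminus\cR)=0\qquad\text{for almost every }t.
\]
\end{theorem}

The strategy comes from Wu's work \cite{Wu} on the $\sigma_k$-Yamabe problem in the negative cone. Wu first uses an Alexandrov-type theorem to expand the solution to second order almost everywhere, and observes that the equation forces the expansion into the interior of the cone of ellipticity. Next, the inverse function theorem produces a nearby smooth solution. Finally, Savin's small perturbation theorem \cite{Savin} transfers smoothness to the weak solution. No a priori bound on the ellipticity is needed.

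Our Alexandrov-type theorem is Theorem~\ref{alex}. The parabolic version of Savin's theorem \cite{YWang} does not apply as stated, because our graphs may jump in time and our operator takes infinite values. We prove the version we need in Section~\ref{local}.

Theorem~\ref{main1} shows that $u$ is locally constant in the interior of $M\setminus\cR$, which gives the following.

\begin{corollary}
Every weak solution of \eqref{level} is smooth on an open dense set.
\end{corollary}

\subsection{Regularity of Proper Weak Solutions}
Our principal result is obtained by applying the same strategy to a whole level set instead of a point.

\begin{theorem}\label{main2}
Let $n\le7$, and let $u$ be a weak solution of \eqref{level} that is proper on $I$. The set $\cS\subset I$ of singular times is relatively closed, and $\cS\cap[a,b]$ has upper Minkowski dimension at most $1/3$ for every $[a,b]\subset I$. In particular, the flow is classical on an open set of times of full measure.
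\end{theorem}

Here the quantity that we differentiate is the enclosed volume. At a time where it is differentiable, the zero set of $H$ is strictly stable for area. This is exactly the condition under which the implicit function theorem produces nearby smooth hypersurfaces with $H>0$. Their classical flows exist for a uniform time, and this leads to a small perturbation theorem for whole level sets, Theorem~\ref{global}. The exponent $1/3$ comes from a quantitative form of the first step, Proposition~\ref{growth}.

Theorem~\ref{global} also gives a characterization of the regular times.

\begin{corollary}\label{criterion}
In the setting of Theorem~\ref{main2}, a time $t\in I$ is regular if and only if the flow does not jump at $t$ and $H>0$ almost everywhere on $\{u=t\}$.
\end{corollary}

Theorem~\ref{main2} applies, with $I=(0,\infty)$ and $n\le7$, to the solutions constructed in \cite[Theorem 3.1]{HI1} outside a bounded smooth initial set. These include the flow used there to prove the Riemannian Penrose inequality.

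\subsection{Future Directions}
The set $\cS$ can be uncountable. For the metric $dr^2+f(r)^2g_{S^{n-1}}$ with $f>0$ smooth and strictly increasing, $u=(n-1)\log f$ is a weak solution. Its singular times are its critical values, which may form a Cantor set. This set has dimension zero, and we do not know whether the bound $1/3$ is optimal.

For $n\ge8$ the level sets may have the singularities of area-minimizing hypersurfaces, and we prove only Theorem~\ref{main1}. It remains open whether $\{u=t\}\setminus\cR$ has dimension at most $n-8$ for almost every $t$.

Section~\ref{known} reviews earlier work, and Section~\ref{setup} writes a weak solution as a family of graphs. Sections~\ref{diff} and~\ref{local} prove Theorem~\ref{main1}. Sections~\ref{whole} and~\ref{times}, which can be read directly after Section~\ref{setup}, prove Theorem~\ref{main2}.

\section{Overview of Known Results}\label{known}
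\subsection{The Inverse Mean Curvature Flow}
Gerhardt \cite{Ge} and Urbas \cite{Ur} proved long time existence for star-shaped hypersurfaces of $\mathbb R^n$ with $H>0$. Huisken and Ilmanen \cite{HI1} developed the weak theory, and Moser \cite{Mo} later obtained weak solutions as limits of logarithms of $p$-harmonic functions. Besides the Penrose inequality, the applications include the computation of the Yamabe invariant of $\mathbb{RP}^3$ by Bray and Neves \cite{BN}.

It is shown in \cite{HI1} that the sublevel sets have $C^{1,\alpha}$ boundaries when $n\le7$. The same paper shows that the flow is classical for a short time if it starts from a smooth, strictly outward minimizing hypersurface with $H>0$. Heidusch \cite{He} improved the regularity of the level sets to $C^{1,1}$. We do not use this improvement.

In \cite{HI2}, Huisken and Ilmanen proved a lower bound for $H$ on star-shaped flows in $\mathbb R^n$ that is independent of the initial lower bound. They deduced that weak solutions are smooth once they become star-shaped. Smoothness at large times was extended to Schwarzschild space by Li and Wei \cite{LW}, and to asymptotically hyperbolic three-manifolds by Shi and Zhu \cite{SZ}.

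The work closest to Section~\ref{whole} is \cite{HI2}. From it we take the plan of approximating a rough level set, bounding $1/H$ by integral estimates, and identifying the limit by uniqueness. Our contribution is to replace star-shapedness by a condition that every proper weak solution satisfies at most times.

\subsection{Partial Regularity via Small Perturbations}
Armstrong, Silvestre, and Smart \cite{ASS} combined Savin's theorem with a quantitative differentiability estimate to bound the dimension of the singular set for uniformly elliptic equations. Shankar and Yuan \cite{SY} combined it with an Alexandrov-type theorem for Hessian equations, and Wu \cite{Wu} treated the equations of conformal geometry. Bhattacharya, Orriols, and Skorobogatova \cite{BOS} recently applied it to Hamiltonian stationary graphs.

\section{Set up and Technical Tools}\label{setup}
We write $P(E;K)$ for the perimeter of $E$ in $K$.

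\begin{theorem}\cite[Section 1, Theorem 2.2, Lemma 2.3]{HI1}\label{HI}
Let $u$ be a weak solution on $M$.
\begin{enumerate}
\item If $E=\{u<t\}$ or $E=\{u\le t\}$, and $E\triangle F\Subset K\Subset M$ with $K$ open, then
\begin{equation}\label{minim}
P(E;K)-\int_{E\cap K}|\nabla u|\le P(F;K)-\int_{F\cap K}|\nabla u|.
\end{equation}
\item For every constant $c$, both $u+c$ and $\min(u,c)$ are weak solutions. A smooth solution of \eqref{level} with nonvanishing gradient is a weak solution on its domain.
\item If $v$ is another weak solution on $M$ and $\{v>u\}\Subset M$, then $v\le u$.
\end{enumerate}
\end{theorem}

By \eqref{minim}, the sublevel sets are almost minimizers of perimeter with locally uniform constants. We use three standard properties of such sets \cite[Theorem 1.3]{HI1}, \cite[Part III]{Ma}. A boundary that is sufficiently flat in a small ball is a $C^{1,\alpha}$ graph in a smaller ball, with uniform estimates. If $n\le7$, the whole boundary is $C^{1,\alpha}$. Convergence in $L^1$ to a set with $C^1$ boundary implies $C^1$ convergence of the boundaries.

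A \emph{collar} is a precompact Fermi coordinate neighborhood $\Sigma\times(-s_0,s_0)$ of a smooth two-sided hypersurface $\Sigma$. In it $g=ds^2+g_s$, and the volume element is $\sJ(x,s)\,dx\,ds$. We write $D$ for derivatives along $\Sigma$. The graph of a function $w$ has area
\[
\cA(w)=\int_\Sigma\sA(x,w,Dw)\,dx,\qquad \sA(x,z,p)=\sJ(x,z)\sqrt{1+|p|^2_{g_z}}.
\]
If $H[w]$ is its mean curvature for the upward normal, the first variation is
\begin{equation}\label{first}
\cA'(w)\zeta=\int_\Sigma\sA_z\zeta+\sA_p\cdot D\zeta=\int_\Sigma\sJ H[w]\,\zeta,
\end{equation}
with $\sJ$ evaluated on the graph. The second variation is
\[
\cA''(w)(\zeta)=\int_\Sigma\sA_{pp}(D\zeta,D\zeta)+2\zeta\,\sA_{zp}\cdot D\zeta+\sA_{zz}\zeta^2.
\]
For graphs, \eqref{flow} reads
\begin{equation}\label{graph}
\partial_tw\;\cN[w]=1,
\end{equation}
where
\[
\cN[w]=\frac{\sJ H[w]}{\sA}=-a^{ij}(x,w,Dw)w_{ij}+b(x,w,Dw).
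\]
The coefficients are smooth, and $(a^{ij})$ is positive definite.

Subtracting two copies of \eqref{first}, we see that $z=w_2-w_1$ satisfies
\begin{equation}\label{difference}
-\dv(\mathsf aDz+\mathsf bz)+\mathsf b\cdot Dz+\mathsf cz=\sJ H[w_2]-\sJ H[w_1].
\end{equation}
The ellipticity of $\mathsf a$ and the $L^\infty$ norms of the coefficients are controlled by the $C^1$ norms of $w_1$ and $w_2$.

\begin{definition}
A \emph{window} is a collar together with an open interval $I_0$ such that, in the collar and for $t\in I_0$,
\begin{equation}\label{wpm}
\{u<t\}=\{s<w^-(x,t)\},\qquad\{u\le t\}=\{s\le w^+(x,t)\}.
\end{equation}
We require that $|w^\pm|\le s_0/2$, that $w^\pm(\cdot,t)$ is bounded in $W^{2,p}(\Sigma)$ for each $p<\infty$, and that $0\le H[w^\pm(\cdot,t)]\le C$, all uniformly in $t$. The window is \emph{closed} if $\Sigma$ is a closed manifold and the collar contains $u^{-1}(I_0)$.
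\end{definition}

In a window, $w^+$ is upper semicontinuous and $w^-$ is lower semicontinuous. They coincide except at countably many times, and we write $w$ where they do. Since $u$ is Lipschitz,
\begin{equation}\label{speed}
w^-(x,t')-w^+(x,t)\ge c(t'-t)\qquad\text{for }t<t'.
\end{equation}

\begin{lemma}\label{windows}
Let $u$ be a weak solution.
\begin{enumerate}
\item If $u$ is differentiable at $p$ and $\nabla u(p)\ne0$, there is a window whose collar contains $p$ and whose interval contains $u(p)$.
\item Let $n\le7$ and let $u$ be proper on $I$. Each $t_0\in I$ is the right endpoint of the interval of a closed window, and the left endpoint of another.
\item If in addition there is no jump at $t_0$, then $\{u=t_0\}$ is a closed $C^{1,\alpha}$ hypersurface. Any collar in which it is a $C^1$ graph of height less than $s_0/2$, with $u<t_0$ below it, belongs to a closed window with $t_0\in I_0$.
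\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $u$ is close to a linear function in a small ball about $p$. The level sets with $t$ near $u(p)$ are therefore flat in that ball.

In (2), the sublevel sets converge locally in $L^1$ to $\{u<t_0\}$ as $t\uparrow t_0$, and to $\{u\le t_0\}$ as $t\downarrow t_0$. Their compact boundaries converge in $C^1$. They are thus graphs in a collar about a mollification of the limiting boundary. In (3), the two limits agree.

This gives \eqref{wpm} up to null sets, with uniform $C^{1,\alpha}$ bounds. The function $w^-$ is left continuous in $t$, the function $w^+$ is right continuous, and $u$ is continuous. Hence \eqref{wpm} holds exactly. Upward and downward variations in \eqref{minim} give $0\le H\le\sup|\nabla u|$ weakly. Difference quotients and the Calder\'on--Zygmund estimate then give the $W^{2,p}$ bounds, after shrinking $\Sigma$ in case (1).
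\end{proof}

The next observation lets us use test functions even at jump times.

\begin{lemma}\label{visc}
In a window, suppose that a smooth function $\psi$ touches $w^+$ from above at $(x_0,t_0)$. Then $\psi_t>0$ and $\psi_t\cN[\psi]\le1$ at that point. If $\psi$ touches $w^-$ from below, then $\psi_t>0$ and $\psi_t\cN[\psi]\ge1$ there.
\end{lemma}

\begin{proof}
The positivity of $\psi_t$ follows from \eqref{speed}. Near $p=(x_0,\psi(x_0,t_0))$, define $v$ by $v(x,\psi(x,t))=t$. By \eqref{wpm}, $v$ touches $u$ at $p$, from below in the first case and from above in the second. A perturbation of fourth order makes the contact strict. Put $X=\nabla v/|\nabla v|$.

For small $\sigma>0$, let $\eta=(v+\sigma-u)_+$ in the first case, and $\eta=-(u-v+\sigma)_+$ in the second. Using $u+\eta$ in Definition~\ref{weak} gives
\[
\int_{\{\eta\neq0\}}(1-\eta)|\nabla u|\le\int_{\{\eta\ne0\}}|\nabla v|.
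\]
On this set $|\nabla u|\ge X\cdot\nabla u=|\nabla v|-X\cdot\nabla\eta$. Integration by parts yields
\[
\int\eta\Bigl[\Bigl(1-\frac\eta2\Bigr)\dv X-|\nabla v|\Bigr]\le0.
\]
Letting $\sigma\to0$, we obtain $\dv X\le|\nabla v|$ at $p$ in the first case, and the reverse inequality in the second. Finally, $\dv X/|\nabla v|=\psi_t\cN[\psi]$ at $p$.
\end{proof}

\section{Second-Order Differentiability of Weak Solutions}\label{diff}
We work in a window, using local coordinates on $\Sigma$. For $X_0=(x_0,t_0)$, let
\[
Q_r(X_0)=B_r(x_0)\times(t_0-r^2,t_0+r^2).
\]
A \emph{paraboloid} is a function $P(x,t)=P_0(x)+\phi t$, where $P_0$ is a polynomial of degree at most two. It is \emph{admissible at $X_0$} if $\phi>0$ and $\phi\,\cN[P](X_0)=1$. In particular, $H[P](X_0)>0$.

\begin{theorem}\label{alex}
For almost every $X_0\in\Sigma\times I_0$ there is a paraboloid $P$, admissible at $X_0$, such that
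\begin{equation}\label{expansion}
\sup_{Q_r(X_0)}|w^\pm-P|=o(r^2).
\end{equation}
\end{theorem}

\begin{proof}
The distribution $\mu=\partial_tw$ is a nonnegative measure. Almost every $X_0$ has the following properties. First, $w^+(\cdot,t_0)=w^-(\cdot,t_0)$. Second, this function has a second-order Taylor expansion at $x_0$, since it lies in $W^{2,p}$ with $p>m$. Third, by differentiation of measures in the parabolic metric, there is a number $\phi$ with
\[
|\mu-\phi\,dx\,dt|(Q_r(X_0))=o(r^{m+2}).
\]

For $|t-t_0|<r^2$, put $z=w^\pm(\cdot,t)-w(\cdot,t_0)-\phi(t-t_0)$. Then
\[
\int_{B_{2r}(x_0)}|z|=o(r^{m+2})
\]
uniformly in $t$. Apart from an additive constant of size $O(r^2)$, the function $z$ solves \eqref{difference} with bounded right-hand side. The local maximum estimate on balls of radius $\theta r$ gives
\[
\sup_{B_r(x_0)}|z|\le C\theta^{-m}o(r^2)+C\theta^2r^2+Cr^3
\qquad(0<\theta<1).
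\]
Since $\theta$ is arbitrary, \eqref{expansion} follows.

By \eqref{speed}, $\phi>0$. Fix $\epsilon>0$ and let $\chi=|x-x_0|^2+r^{-2}(t-t_0)^2$. For small $r$, the function $w^+-P-\epsilon\chi$ has an interior maximum in $Q_r(X_0)$, and $w^--P+\epsilon\chi$ has an interior minimum. Apply Lemma~\ref{visc} at these points. Letting $r\to0$ and then $\epsilon\to0$ gives $\phi\,\cN[P](X_0)=1$.
\end{proof}

\section{Local Regularity}\label{local}
This section proves the pointwise small perturbation theorem.

\begin{theorem}\label{pointwise}
If \eqref{expansion} holds with a paraboloid admissible at $X_0$, then $w^+=w^-$ near $X_0$, and this function is a smooth solution of \eqref{graph} there.
\end{theorem}

Following Savin \cite{Savin}, we improve flatness by linearizing. The necessary compactness is supplied by the next lemma. Its proof uses sliding paraboloids and the parabolic contact map of Tso \cite{Tso}.

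\begin{lemma}\label{compact}
Let $U\subset\mathbb R^m\times\mathbb R$ be open. Let $-1\le v_k^-\le v_k^+\le1$ on $U$, with $v_k^+$ upper semicontinuous, $v_k^-$ lower semicontinuous, and $v_k^+=v_k^-$ almost everywhere. Suppose that for each $L$ there are positive numbers $\epsilon_k\to0$ such that
\begin{equation}\label{approx}
\pm(\chi_t-\Delta\chi)\le\epsilon_k
\end{equation}
at every local maximum of $\pm(v_k^\pm-\chi)$ at which the smooth function $\chi$ satisfies $|D\chi|+|D^2\chi|\le L$. Then, along a subsequence, $v_k^\pm$ converge locally uniformly to the same solution of the heat equation.
\end{lemma}

\begin{proof}
Take concentric balls $B\Subset B'$ with $\overline{B'}\times[T_0,T_1]\subset U$, and let $Q=B\times(T_0,T_1)$. Fix a small $\delta>0$.

\noindent\textbf{Step 1.} We show that the inequality
\begin{equation}\label{onesided}
\pm\bigl(v_k^\pm(y,s)-v_k^\pm(x,t)\bigr)\le\frac C\delta\bigl(|x-y|+t-s\bigr)
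\end{equation}
holds for all $(y,s)\in B'\times[T_0,t]$, provided $(x,t)\in Q$ lies outside a set of measure at most $C\sqrt\delta+o(1)$ as $k\to\infty$.

By symmetry it suffices to treat $v=v_k^+$. The sup-convolutions
\[
\sup_Y\Bigl(v(Y)-\frac{|X-Y|^2}{2\sigma}\Bigr)
\]
inherit \eqref{approx} and decrease pointwise to $v$ as $\sigma\to0$. By Fatou's lemma we may therefore assume that $v$ is Lipschitz and semiconvex.

For $\xi\in\overline B$, set
\[
\mathcal M(\xi,t)=\max\Bigl\{\delta v(x,s)+s-\tfrac12|x-\xi|^2:\ x\in\overline{B'},\ T_0\le s\le t\Bigr\}.
\]
This function is Lipschitz and nondecreasing in $t$, and $|\mathcal M-t|\le\delta$. Let $\Gamma$ be the set of points $(x,t)$ that realize $\mathcal M(\xi,t)$ for some $\xi$. At such a point \eqref{onesided} holds, $|x-\xi|\le2\sqrt\delta$, and $\xi=x-\delta Dv$. By semiconvexity, the map $x\mapsto\xi$ is Lipschitz on each time slice of $\Gamma$. Its image contains every $\xi$ with $\partial_t\mathcal M(\xi,t)>0$.

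At almost every point of $\Gamma$, the function $v$ is twice differentiable, and
\[
I-\delta D^2v\ge0,\qquad 1+\delta v_t\ge0.
\]
Moreover, $\partial_t\mathcal M(\xi,t)=1+\delta v_t$ whenever the left-hand side exists. Form $S\ge D^2v$ by raising all eigenvalues below $-(m+2)/\delta$ to that value. Then \eqref{approx}, with $L$ depending only on $\delta$ and $m$, gives $v_t-\operatorname{tr}S\le\epsilon_k$. If an eigenvalue had been raised, we would have $\operatorname{tr}S\le-3/\delta$, which is impossible for large $k$. Hence $v_t-\Delta v\le\epsilon_k$, and
\[
(1+\delta v_t)\det(I-\delta D^2v)\le e^{\delta(v_t-\Delta v)}\le e^{\delta\epsilon_k}.
\]
The area formula on time slices now gives
\[
|B|(T_1-T_0-2\delta)\le\int_Q\partial_t\mathcal M\le e^{\delta\epsilon_k}|\Gamma|.
\]
Since $\Gamma$ lies within distance $2\sqrt\delta$ of $Q$, the claim follows.

\noindent\textbf{Step 2.} Let $V_k^+$ be the sup-convolution of $v_k^+$, and $V_k^-$ the inf-convolution of $v_k^-$, with $\sigma=\delta^4$. Their values at $X$ involve only points within distance $2\delta^2$ of $X$. Suppose that both inequalities \eqref{onesided} hold at $X+(0,2\delta^2)$ and that $v_k^+=v_k^-$ there. If $X$ is at distance more than $2\delta^2$ from $\partial Q$, then $V_k^+(X)-V_k^-(X)\le C\delta$. Therefore
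\[
\int_Q(V_k^+-V_k^-)\le C\sqrt\delta+o(1).
\]

For fixed $\delta$ these functions are uniformly Lipschitz. Along a diagonal subsequence they converge, for each $\delta$ in a sequence tending to zero, to functions $V^{\pm,\delta}$. By \eqref{approx}, $V^{+,\delta}$ is a subsolution and $V^{-,\delta}$ a supersolution of the heat equation. Their difference is a nonnegative subsolution that tends to zero in $L^1_{\rm loc}$, and hence locally uniformly.

The functions $V^{\pm,\delta}$ are monotone in $\delta$, so they have a common locally uniform limit. This limit solves the heat equation. The lemma follows from $V_k^-\le v_k^-\le v_k^+\le V_k^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pointwise}]
Call $|DP(X)|+|D^2P|+\phi+\phi^{-1}$ the \emph{size} of $P$ at $X$.

\noindent\textbf{Step 1.} Given $K$, we find $\theta,\epsilon_0\in(0,1)$ and $C$ with the following property. Suppose that $\epsilon\le\epsilon_0$ and $r\le\epsilon^2$, that $P$ is admissible and of size at most $K$ at $X$, and that
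\begin{equation}\label{flat}
|w^\pm-P|\le\epsilon r^2\quad\text{in }Q_r(X).
\end{equation}
Then there is a paraboloid $P'$, admissible at $X$, with $|P'-P|\le C\epsilon r^2$ in $Q_r(X)$ and
\begin{equation}\label{improved}
|w^\pm-P'|\le\theta^{1/2}\epsilon(\theta r)^2\quad\text{in }Q_{\theta r}(X).
\end{equation}

Consider a sequence of such data with $\epsilon\to0$. Translate $X$ to the origin and put
\[
v^\pm(x,t)=\frac{(w^\pm-P)(rx,r^2t)}{\epsilon r^2}.
\]
Let $\chi$ touch $v^+$ from above or $v^-$ from below at a point where $|D\chi|+|D^2\chi|\le L$. The corresponding test function $\psi$ for $w^\pm$ satisfies
\[
\psi_t=\phi+\epsilon\chi_t,\qquad\cN[\psi]=\phi^{-1}-\epsilon a_0^{ij}\chi_{ij}+O(r),
\]
where $a_0^{ij}$ is evaluated on $P$ at $X$. By Lemma~\ref{visc},
\[
\pm(\chi_t-\phi^2a_0^{ij}\chi_{ij})\le C(K,L)\epsilon.
\]
Along a subsequence, $\phi^2a_0^{ij}$ converges to a positive definite matrix. After a linear change of variables, Lemma~\ref{compact} shows that $v^\pm$ converge locally uniformly to a solution $v$ of the limiting equation, with $|v|\le1$.

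The Taylor paraboloid $\Pi$ of $v$ satisfies $|v-\Pi|\le C\theta^3$ in $Q_\theta$. Fix $\theta=\theta(K)$ with $C\theta^3\le\frac12\theta^{5/2}$. The paraboloid $P+\epsilon r^2\Pi(x/r,t/r^2)$ becomes admissible after a change of size $o(\epsilon)$ in its coefficient of $t$. It then satisfies \eqref{improved} far along the subsequence. This proves the claim by contradiction.

\noindent\textbf{Step 2.} Let $K$ exceed twice the size of the paraboloid in \eqref{expansion}. Choose $\epsilon$ small, and then $r$ small. At every $X\in Q_r(X_0)$ we can change the coefficient of $t$ by $O(r)$ to obtain an admissible paraboloid satisfying \eqref{flat}.

The condition $r\le\epsilon^2$ is preserved when $(r,\epsilon)$ is replaced by $(\theta r,\theta^{1/2}\epsilon)$. The successive changes in size have sum $O(\epsilon)$, so Step 1 can be iterated indefinitely. Thus at every such $X$ there is an admissible $P_X$ with $|w^\pm-P_X|\le C\rho^{5/2}$ in $Q_\rho(X)$, for all $\rho\le r$.

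It follows that $w^+=w^-$ is a classical solution of class $C^{2+1/2,\,1+1/4}$ near $X_0$, with $\cN[w]>0$. Schauder theory gives smoothness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Where $w$ is a smooth solution, $(x,t)\mapsto(x,w(x,t))$ is a local diffeomorphism onto a subset of $\cR$. By Theorems~\ref{alex} and~\ref{pointwise}, in each window almost every point of almost every level set is regular. The coarea formula gives $\nabla u=0$ almost everywhere on the nonregular part of the window. By Lemma~\ref{windows}(1), countably many windows cover the set where $\nabla u$ exists and is nonzero. The equivalence in the theorem is again the coarea formula.
\end{proof}

\section{Regularity Along a Whole Level Set}\label{whole}
In this section $\Sigma$ is closed. Let $w\in\bigcap_{p<\infty}W^{2,p}(\Sigma)$ have bounded nonnegative mean curvature, and put
\[
\cZ(w)=\{\zeta\in W^{1,2}(\Sigma):\ H[w]\,\zeta=0\text{ almost everywhere}\}.
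\]

\begin{definition}
The function $w$ is \emph{nondegenerate} if $\cA''(w)(\zeta)>0$ for every nonzero $\zeta\in\cZ(w)$.
\end{definition}

\begin{theorem}\label{global}
In a closed window, suppose that $w^+(\cdot,t_0)=w^-(\cdot,t_0)$ and that this function is nondegenerate. Then $t_0$ is a regular time.
\end{theorem}

We first construct the smooth solution with which $u$ will be compared.

\begin{proposition}\label{existence}
Let $w_0$ be nondegenerate and let $H_0>0$. There are $\eta,\tau,c>0$ with the following property. Suppose that $w_1\in\bigcap_{p<\infty}W^{2,p}(\Sigma)$ satisfies
\[
\|w_1-w_0\|_{C^1}\le\eta,\qquad0\le H[w_1]\le H_0.
\]
Then \eqref{graph} has a smooth solution $\tilde w$ on $\Sigma\times(0,\tau]$ such that $\partial_t\tilde w\ge c$ and $\tilde w(\cdot,t)\to w_1$ uniformly as $t\to0$.
\end{proposition}

\begin{proof}
Constants may depend on the collar, $w_0$, and $H_0$, but not on $w_1$.

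\noindent\textbf{Step 1.} We find $\Lambda,c,\eta>0$ such that
\begin{equation}\label{coercive}
\cA''(w)(\zeta)+\Lambda\,\cA'(w)(\zeta^2)\ge c\|\zeta\|_{W^{1,2}}^2
\qquad\text{if }\|w-w_0\|_{C^1}\le4\eta.
\end{equation}
Suppose that no $\Lambda$ and $c$ work for $w=w_0$. Then there are $\zeta_j$ with $\|\zeta_j\|_{W^{1,2}}=1$ and
\[
\cA''(w_0)(\zeta_j)+j\int_\Sigma\sJ H[w_0]\zeta_j^2\le\frac1j.
\]
A weak limit $\zeta$ lies in $\cZ(w_0)$ and satisfies $\cA''(w_0)(\zeta)\le0$, so $\zeta=0$. Hence $\zeta_j\to0$ in $L^2$ along a subsequence. Since $\sA_{pp}$ is positive definite, also $D\zeta_j\to0$ in $L^2$, a contradiction.

Both quadratic forms in \eqref{coercive} depend continuously on $w\in C^1$. This gives $\eta$, which we take so small that all these graphs lie in a compact part of the collar.

\noindent\textbf{Step 2.} We approximate $w_1$ by smooth functions with $H>0$. Fix $p>n$ and consider the $C^1$ map
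\[
\mathcal G\colon W^{2,p}\times L^p\times C^0\to L^p,\qquad
\mathcal G(w,h,f)=\sJ H[w]-he^{-\Lambda(w-f)},
\]
defined near $(w_1,\sJ H[w_1],w_1)$, where it vanishes. Its derivative in $w$ at this point is an elliptic operator with continuous leading coefficients and lower-order coefficients in $L^p$. It is therefore Fredholm of index zero. Its quadratic form is the left-hand side of \eqref{coercive} with $w=w_1$, so it is invertible.

Choose smooth, positive, uniformly bounded $h_j\to\sJ H[w_1]$ in $L^p$, and smooth $f_j\to w_1$ uniformly. The implicit function theorem gives $w^j\to w_1$ in $W^{2,p}$ with $\mathcal G(w^j,h_j,f_j)=0$. These functions are smooth by Schauder theory, and $0<H[w^j]\le C$.

\noindent\textbf{Step 3.} For large $j$, let $w$ be the classical solution of \eqref{graph} starting at $w^j$. We estimate it on any interval $[0,T]$, $T\le1$, on which it exists and $\|w-w_0\|_{C^1}\le4\eta$.

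Let $N_t$ be the graph at time $t$, with second fundamental form $\mathrm{II}$ and area element $d\mu$. Put $\psi=1/H$ and $q=|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)$. In the normal parametrization,
\begin{equation}\label{evolution}
\partial_tH=-\Delta\psi-q\psi,\qquad\partial_t\,d\mu=d\mu.
\end{equation}
Since $q\ge-C$, the maximum principle gives $H\le C$. The H\"older gradient estimate and the Calder\'on--Zygmund estimate \cite[Chapters 9 and 13]{GT} then give
\begin{equation}\label{W2p}
\|w(\cdot,t)\|_{W^{2,p}}+\|q\|_{L^p(N_t)}\le C_p\qquad(p<\infty).
\end{equation}

Let $\phi=\partial_tw$. It is comparable to $\psi$, so $\phi\ge c$. By \eqref{first} and \eqref{graph},
\begin{equation}\label{firstflow}
\cA'(w)\zeta=\int_\Sigma\sA\,\phi^{-1}\zeta.
\end{equation}
Differentiating in $t$ with $\zeta$ fixed, and then setting $\zeta=\phi$, we get
\[
\cA''(w)(\phi)=\int_\Sigma\partial_t\sA-\sA\,\partial_t\log\phi.
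\]
Since $\partial_t\sA=\sA_z\phi+\sA_p\cdot D\phi$, the function $y(t)=\int_\Sigma\sA\log\phi$ satisfies
\begin{align*}
y'&=-\cA''(w)(\phi)+\int_\Sigma(1+\log\phi)\,\partial_t\sA\\
&=-\cA''(w)(\phi)+\cA'(w)(\phi\log\phi)+\int_\Sigma\sA_z\phi.
\end{align*}
By \eqref{firstflow}, the middle term equals $y$, and $\cA'(w)(\phi^2)=\int\sA\phi$. Thus the extra term in \eqref{coercive} is only linear in $\phi$, and
\begin{equation}\label{entropy}
y'\le-c\|\phi\|_{L^2}^2+C.
\end{equation}

We have $-C\le y\le C\|\phi\|_{L^2}^{1/2}$. Hence $y'\le-cy_+^4+C$, and
\begin{equation}\label{ybound}
y(t)\le Ct^{-1/3}
\end{equation}
regardless of the value of $y(0)$. Integrating \eqref{entropy} over $[t/2,t]$ and using the Cauchy--Schwarz inequality gives $\int_{t/2}^t\|\phi\|_{L^2}\le Ct^{1/3}$. We sum over dyadic intervals and interpolate with \eqref{W2p}. For some $\gamma>0$, this yields
\begin{equation}\label{displacement}
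\|w(\cdot,t)-w^j\|_{C^1}\le Ct^\gamma.
\end{equation}

\noindent\textbf{Step 4.} We bound $\psi$ at positive times by a Moser iteration. Let $p\ge3$ and $f=\psi^{1+p/2}$. Integrals in this step are over $N_t$. By \eqref{evolution},
\[
\frac d{dt}\int\psi^p=-\frac{4p(p+1)}{(p+2)^2}\int|\nabla f|^2+p\int qf^2+\int\psi^p.
\]
The coefficient of the gradient term has absolute value greater than one, and $\psi^p\le Cf^2$. By \eqref{W2p} and the Gagliardo--Nirenberg inequality, there is $\beta=\beta(n)\geq1$ such that
\[
\kappa\int(1+|q|)f^2\le\int|\nabla f|^2+C\kappa^\beta\Bigl(\int f\Bigr)^2\qquad(\kappa\ge1).
\]
Consequently, for every $\lambda\ge1$,
\begin{equation}\label{moser}
\frac d{dt}\int\psi^p+\lambda\int f^2\le C(\lambda p)^\beta\Bigl(\int f\Bigr)^2.
\end{equation}

Fix $\sigma\in(0,T/3)$. For $t\ge\sigma$ and large $k$, \eqref{ybound} shows that $\{\psi>k\}$ has area at most $C_\sigma/\log k$. For $p=3$ we thus have
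\[
\Bigl(\int f\Bigr)^2\le\frac{C_\sigma}{\log k}\int f^2+Ck^5.
\]
Taking $\lambda=1$ and $k$ large, we find that $Y=\int\psi^3$ satisfies $Y'\le-cY^{5/3}+C_\sigma$. Hence $Y\le C_\sigma$ for $t\ge2\sigma$.

Now put
\[
p_i=2^i+2,\qquad t_i=(3-2^{-i})\sigma,\qquad B_i=1+\sup_{t_i\le t\le T}\int\psi^{p_i}.
\]
For $p=p_{i+1}$ we have $f=\psi^{p_i}$. Choosing $\lambda=C(\beta+1)/(t-t_i)$ in \eqref{moser} gives
\[
\frac d{dt}\Bigl((t-t_i)^{\beta+1}\int\psi^{p_{i+1}}\Bigr)\le Cp_{i+1}^\beta B_i^2\qquad(t>t_i).
\]
Therefore $B_{i+1}\le C_\sigma^{i+1}B_i^2$, and $B_i^{2^{-i}}$ is bounded. We conclude that $\psi\le C_\sigma$ for $t\ge3\sigma$.

\noindent\textbf{Step 5.} For $t\ge3\sigma$, the equation $\partial_tw=1/\cN[w]$ is now uniformly parabolic. It is convex in $D^2w$, and $Dw$ is H\"older continuous in space and time by interpolation. The parabolic Evans--Krylov estimate \cite{LWang} and Schauder theory bound all derivatives for $t\ge4\sigma$, independently of $j$.

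The solution can therefore be continued as long as $t\le1$ and $\|w-w_0\|_{C^1}<4\eta$. By \eqref{displacement}, this holds up to a uniform time $\tau>0$. A subsequential limit as $j\to\infty$ is the required solution. It attains its initial value by \eqref{displacement}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $w_0=w(\cdot,t_0)$, and let $H_0$ bound the mean curvatures in the window. Take $\eta,\tau,c$ from Proposition~\ref{existence}. Since $w^\pm(\cdot,t)\to w_0$ in $C^1$ as $t\to t_0$, we can choose $t_1<t_0<t_2<t_1+\tau$ such that $w_1=w^+(\cdot,t_1)$ satisfies
\[
\|w_1-w_0\|_{C^1}\le\eta,\qquad w^+(\cdot,t_2)<w_1+c\tau.
\]
Let $\tilde w$ be the solution starting at $w_1$. Its graphs foliate
\[
\Omega=\{w_1<s<\tilde w(\cdot,\tau)\}.
\]
Define $\tilde u=t_1+t$ on the graph of $\tilde w(\cdot,t)$. This is a smooth solution of \eqref{level} in $\Omega$ with nonvanishing gradient.

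By Theorem~\ref{HI}(2), $\min(u,t_2)$ and $\min(\tilde u,t_2)$ are weak solutions in $\Omega$. Both are continuous on $\overline\Omega$. They equal $t_1$ on the lower boundary and $t_2$ on the upper boundary. Subtracting a small constant from either one and applying Theorem~\ref{HI}(3) shows that they coincide. Hence $u=\tilde u$ near $\{u=t_0\}$.
\end{proof}

If $H>0$ almost everywhere, then $\cZ=\{0\}$. Thus Corollary~\ref{criterion} follows from Lemma~\ref{windows}(3) and Theorem~\ref{global}.

\section{The Set of Singular Times}\label{times}
We show that within time $\delta$ of a singular time, the flow sweeps out a volume of order almost $\delta^{1/3}$.

\begin{proposition}\label{growth}
Let $n\le7$, let $u$ be proper on $I$, and fix a closed window with $I_0\subset I$. For $0<\epsilon<1/20$ there are $c,a_0>0$ such that, for every singular $t_0\in I_0$ and every $0<a<a_0$,
\[
\Vol\bigl\{|u-t_0|\le a^{3-(m+7)\epsilon}\bigr\}\ge c\,a^{1+m\epsilon}.
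\]
Here the volume is taken within the collar.
\end{proposition}

\begin{proof}
Put $L=a^{-\epsilon}$ and $w^\pm=w^\pm(\cdot,t_0)$. Constants may depend on the window and on $\epsilon$, but not on $a$ or $t_0$.

\noindent\textbf{Step 1.} We first dispose of large jumps. Let $z=w^+-w^-\ge0$. Between the two graphs $\nabla u=0$. Hence \eqref{minim} gives
\begin{equation}\label{jump}
\cA(w^+)=\cA(w^-),\qquad H[w^+]=0\quad\text{on }\{z>0\}.
\end{equation}
For the second assertion, we vary $w^+$ downward within $\{z>0\}$ and use $H\ge0$.

On $\{z=0\}$ the two mean curvatures agree almost everywhere. The right-hand side of \eqref{difference} is therefore nonpositive, and the local maximum estimate gives $\sup z\le C\int z$. If $\sup z\ge a$, then $\Vol\{u=t_0\}\ge ca$ and we are done.

From now on $\sup z<a$. Since $z$ is bounded in $C^{1,\alpha}$ for every $\alpha<1$, interpolation gives $|Dz|\le La^{1/2}$ for small $a$.

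\noindent\textbf{Step 2.} We pass to a collar whose fibers are almost normal to the upper graph. Mollify $w^+$ at scale $a^2$. By the same $C^{1,\alpha}$ bounds, the result is within $a$ of $w^+$ in $C^1$ and has $C^2$ norm at most $L$. Its graph $\Sigma'$ is uniformly bi-Lipschitz to $\Sigma$ and has a collar of width $c/L$. In this collar the Jacobi equation gives $|\partial_s^kg_s|\le CL^k$ for $k\le3$.

Both hypersurfaces are graphs over $\Sigma'$. From now on $w^\pm$, $z$, and $\cA$ refer to the new collar. Then \eqref{jump} still holds, and
\begin{equation}\label{adapted}
|w^\pm|\le Ca,\qquad|Dw^+|\le CLa,\qquad|Dz|\le CLa^{1/2}.
\end{equation}
Write $\mathcal Q=\cA''(w^+)$ and $\cZ=\cZ(w^+)$. The coefficients of $\mathcal Q$ satisfy $\sA_{pp}\ge c$, $|\sA_{zp}|\le CL$, and $|\sA_{zz}|\le CL^2$. Therefore
\begin{equation}\label{garding}
\|\zeta\|_{W^{1,2}}^2\le C\mathcal Q(\zeta)+CL^2\|\zeta\|_{L^2}^2.
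\end{equation}

We claim that every $f\in\cZ$ with $|f|\le Ca$ satisfies
\begin{equation}\label{taylor}
\cA(w^++f)-\cA(w^+)-\tfrac12\mathcal Q(f)\le CL^4a\|f\|_{W^{1,2}}^2.
\end{equation}
If also $|Df|\le CLa^{1/2}$, we claim the same bound for the absolute value of the left-hand side.

Since $\cA'(w^+)f=0$, the left-hand side is the integral of the second-order Taylor remainder of $\sA$. Write
\[
\sA=\mathsf B-\mathsf G,\qquad\mathsf B=\sJ\bigl(1+\tfrac12|p|_{g_z}^2\bigr),\qquad\mathsf G\ge0.
\]
The function $\mathsf B$ is quadratic in $p$, so its remainder has absolute value at most
\[
C\bigl(L^3|f|^3+L^2f^2|Dw^+||Df|+L|f||Df|^2\bigr)\le CL^3a\bigl(f^2+|Df|^2\bigr).
\]
For $|p|\le1$ and $j+k\le2$ we have $|\partial_z^j\partial_p^k\mathsf G|\le CL^j|p|^{4-k}$. Where $|Df|\le CLa^{1/2}$, the remainder of $\mathsf G$ is thus at most $CL^4a(f^2+|Df|^2)$ in absolute value. Elsewhere $|Df|\ge|Dw^+|$, so the Taylor polynomial of $\mathsf G$ is at most $C|Dw^+|^2|Df|^2$. As $\mathsf G\ge0$, its remainder there is at least $-CL^2a^2|Df|^2$. This proves both claims.

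\noindent\textbf{Step 3.} We find a variation that costs little area. Let
\[
\lambda=\inf\{\mathcal Q(\zeta):\ \zeta\in\cZ,\ \|\zeta\|_{L^2}=1\}.
\]
If there is no jump at $t_0$, then Lemma~\ref{windows}(3) and Theorem~\ref{global}, applied in the new collar, give $\lambda\le0$.

If there is a jump, then $0\ne z\in\cZ$ by \eqref{jump}. The two-sided form of \eqref{taylor} with $f=-z$ gives $\mathcal Q(z)\le CL^4a\|z\|_{W^{1,2}}^2$. Using \eqref{garding} and the smallness of $L^4a$, we obtain in both cases
\begin{equation}\label{eigen}
\lambda\le CL^6a.
\end{equation}

The space $\cZ$ is weakly closed and is preserved by taking absolute values. The infimum is therefore attained at some $\zeta\ge0$. Its Euler--Lagrange equation may be tested with truncated powers of $\zeta$, since these belong to $\cZ$. This gives
\[
\int|D\zeta^k|^2\le C(kL)^2\int\zeta^{2k}\qquad(k\ge1).
\]
Nash's inequality yields $\|\zeta\|_{L^{2k}}\le(CkL)^{m/(2k)}\|\zeta\|_{L^k}$. Iterating over $k=1,2,4,\dots$ gives $\sup\zeta\le CL^m\int\zeta$.

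Normalize $\zeta$ so that $\sup\zeta=1$. By \eqref{garding}, \eqref{taylor}, and \eqref{eigen},
\begin{equation}\label{cheap}
\int_{\Sigma'}\zeta\ge cL^{-m},\qquad\cA(w^++a\zeta)-\cA(w^+)\le CL^6a^3.
\end{equation}

\noindent\textbf{Step 4.} Apply \eqref{minim} to $E=\{u\le t_0\}$, with the competitor obtained by replacing $w^+$ by $w^++a\zeta$. Then \eqref{cheap} gives
\[
\int_{\Sigma'}\int_{w^+(x)}^{w^+(x)+a\zeta(x)}|\nabla u|\,ds\,dx\le CL^6a^3.
\]
Let $\delta=L^{m+7}a^3$. The inner integral exceeds $\delta$ on a set of measure at most $CL^{-m-1}$. For almost every other $x$, the whole segment of integration lies in $\{|u-t_0|\le\delta\}$. Since $\zeta\le1$,
\[
\Vol\{|u-t_0|\le\delta\}\ge ca\bigl(cL^{-m}-CL^{-m-1}\bigr)\ge c'aL^{-m}
\]
for small $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The set $\cS=I\cap u(M\setminus\cR)$ is relatively closed because $u$ is proper. By Lemma~\ref{windows}(2), the intervals of finitely many closed windows cover all but finitely many points of a given compact subinterval of $I$. It thus suffices to treat one window.

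Let $\delta=a^{3-(m+7)\epsilon}$, and take singular times $t_1,\dots,t_N$ in the window with mutual distances greater than $2\delta$. The sets $\{|u-t_i|\le\delta\}$ are disjoint, and the collar has finite volume. Proposition~\ref{growth} gives
\[
N\le C\,\delta^{-\frac{1+m\epsilon}{3-(m+7)\epsilon}}
\]
for all small $\delta$. Letting $\epsilon\to0$ proves the theorem.
\end{proof}

\section{Data availability statement}
This work is theoretical and uses no data.

\end{document}
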